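\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,mathtools,thmtools,thm-restate}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Definition,sibling=theorem]{definition}

\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\pmin}{p_{\min}}
\newcommand{\pu}{p_{\mathrm{u}}(q,d)}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Optimal Mixing of Random Cluster Dynamics\\ at the Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics for the random cluster model with parameters $p$ and $q$ on an arbitrary graph of maximum degree $d$. This chain is expected to mix quickly when $p$ is below the uniqueness threshold $\pu$ of the $d$-regular tree. For non-integer $q>1$, the known optimal bounds that reach this far need a special geometry, as in a random regular graph or a lattice, and they do not cover critical points.

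We focus on $1\leq q<2$. Our main result is that, on every graph with $m$ edges and maximum degree $d$, and for all $p\leq \pu$, the mixing time is $\Theta(\log m)$ in continuous time and the spectral gap is at least $\frac23(2-q)$. The constants depend only on $q$, and the threshold itself is included. In particular, there is no critical slowdown on random regular graphs or on the complete graph. At $p=\pu$ we also show that all clusters have size $O(n^{2/3})$, and we find the order of the mixing time of a random walk in the evolving configuration on a regular expander. Our proof builds on the cut edge analysis of Galanis, Goldberg and Mifsud. It replaces their sparsity estimate by an exact identity for the number of non-cut edges in a cluster.
\end{abstract}

\section{Introduction}

Local Markov chains are the standard tool for sampling from Gibbs distributions, and a basic question is how their mixing time responds to a phase transition. On graphs of maximum degree $d$, the relevant transition is usually the uniqueness threshold of the infinite $d$-regular tree. For the hard-core and Ising models, single-site dynamics mixes optimally below this threshold and slows down polynomially at it. In this paper we show that the edge dynamics of the random cluster model with $1\le q<2$ mixes optimally both below the threshold and at it.

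Let $G=(V,E)$ have $n$ vertices and $m$ edges. In a configuration $\eta\in\{0,1\}^E$, an edge $e$ is \emph{open} if $\eta(e)=1$, and the components of the open subgraph are called \emph{clusters}. For $p\in(0,1)$ and real $q\geq1$, the random cluster measure is
\[
\pi_G(\eta)\propto p^{|\eta|}(1-p)^{m-|\eta|}q^{\kappa(\eta)},
\]
where $|\eta|$ counts open edges and $\kappa(\eta)$ counts clusters. We call $e$ a \emph{cut edge} of $\eta$ if no open path avoiding $e$ joins its endpoints. This does not depend on whether $e$ is open. In the \emph{Glauber dynamics} $(\eta_t)_{t\ge0}$, every edge is refreshed at rate $1$. A refreshed cut edge becomes open with probability
\[
\pmin\coloneqq\frac{p}{q(1-p)+p},
\]
and any other refreshed edge becomes open with probability $p$. The chain is reversible with respect to $\pi_G$. Its mixing time $\tmix(G)$ is the first time at which its law is within total variation distance $1/4$ of $\pi_G$, for every initial state.

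For $1\leq q\leq2$, the uniqueness threshold of the tree is $\pu=q/(q+d-2)$, see \cite{Haggstrom}. Equivalently, $p\le\pu$ if and only if $(d-1)\pmin\leq1$. Blanca and Gheissari \cite{BG} proved that $\tmix(G)=\Theta(\log n)$ on random $d$-regular graphs, for every $q\ge1$ and every fixed $p<\pu$. Galanis, Goldberg and Mifsud \cite{GGM} use this as an input to their study of a random walk moving through $(\eta_t)$. They note in passing that rapid mixing of $(\eta_t)$ itself for all $p\leq\pu$ is an open question.

The difficulty is that updates are not local, since changing one edge can change the cut status of many others. The arguments of \cite{BG,GGM} deal with this in two steps. After a burn-in period all clusters are small, and small clusters in a tree-like graph contain almost no cycles. The second step fails on graphs with many short cycles. The first fails at $p=\pu$ even on a random regular graph, because $\pi_G$ then dominates critical percolation and has clusters of polynomial size.

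Our main result needs neither small clusters nor a tree-like graph.

\begin{restatable}{theorem}{mainThm}\label{thm:main}
Let $d\geq3$, $1\leq q\leq2$ and $0<p\leq\pu$, with $p<\pu$ if $q=2$. Let
\[
\delta\coloneqq1-(q-1)(d-1)\pmin,
\]
so that $\delta>0$ and $\delta\geq2-q$. For every graph $G$ with $m\geq1$ edges and maximum degree at most $d$, the Glauber dynamics has spectral gap at least $2\delta/3$, and
\[
\tfrac12\log(\delta m)-5\ \leq\ \tmix(G)\ \leq\ \frac{3}{2\delta}\log(4m).
\]
\end{restatable}

Thus, for $q<2$, we have $\tmix(G)=\Theta(\log m)$ uniformly in $d$, in $G$ and in $p\leq\pu$. This includes the critical point on random regular graphs. It also includes the complete graph $K_n$ for all $p$ up to and including its critical value $q/n$. In discrete time the upper bound is $O(\delta^{-1}m\log m)$ updates. The bound comes from the monotone coupling, so coupling from the past \cite{ProppWilson} with a dynamic connectivity structure \cite{HLT} gives an exact sampler with expected running time $O(\delta^{-1}m\log^3m)$.

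The proof allows parallel edges and one vertex of arbitrary degree, so it covers wired boundary conditions. Appendix~\ref{app:weights} treats edge-dependent parameters.

The same ideas describe the clusters at the threshold.

\begin{restatable}{theorem}{clusterThm}\label{thm:clusters}
Let $d\geq3$, $1\leq q<2$ and $p\leq\pu$. Let $G$ be an $n$-vertex graph of maximum degree at most $d$. For every vertex $v$ and every integer $k\geq1$, the cluster $C_v$ of $v$ satisfies
\[
\pi_G\big(|C_v|>k\big)\leq\frac{9d}{(2-q)\,k^{1/2}},
\qquad\text{and}\qquad
\pi_G\Big(\max_u|C_u|>k\Big)\leq\frac{9d\,n}{(2-q)\,k^{3/2}}.
\]
\end{restatable}

Critical percolation on a random $d$-regular graph has a component of order $n^{2/3}$ \cite{NP}. Hence, on such a graph, the largest cluster at $p=\pu$ has order exactly $n^{2/3}$.

Finally, consider the joint process of \cite{LelliStauffer,GGM} on a $d$-regular graph. The edges follow the Glauber dynamics run at rate $\mu$. At rate $1$, a walker picks a uniformly random incident edge and crosses it if it is open. Write $\tmix^{(\mu,p,q)}(G)$ for the mixing time of this process. The analysis in \cite{GGM} requires $p<\pu$, and Theorem~\ref{thm:main} lets us treat the critical case.

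\begin{restatable}{theorem}{walkThm}\label{thm:walk}
Fix $d\geq3$, $1\leq q<2$ and $\lambda>0$, and let $p=\pu$. Let $G$ be a $d$-regular graph on $n$ vertices whose simple random walk has spectral gap at least $\lambda$. Then, uniformly in $\mu>0$,
\[
\tmix^{(\mu,p,q)}(G)=\Theta\big((1+1/\mu)\log n\big).
\]
\end{restatable}

Random $d$-regular graphs satisfy this hypothesis with high probability, for some $\lambda=\lambda(d)$ \cite{Friedman}.

Two cases are not settled here. At the Ising endpoint $q=2$, $p=\pu$, we have $\delta=0$ and Theorem~\ref{thm:main} gives nothing. For $q>2$, its proof is valid whenever $\delta>0$, but this is only part of the interval $p<\pu$. For $q>2$ one should not expect optimal mixing at the threshold itself, in view of the slowdown of the mean-field Potts model at the corresponding point \cite{CDLLPS}.

\vskip0.2cm
\noindent\textbf{Related Work.}
The closest result is that of Blanca and Gheissari \cite{BG} discussed above. For $q\leq2$, Theorem~\ref{thm:main} extends it to all graphs of maximum degree $d$, and for $q<2$ it adds the endpoint. On random regular graphs, Blanca, Gheissari, Park and Zhang have studied the low-temperature dynamics \cite{BGPZlow} and have shown that the Swendsen--Wang dynamics mixes in $O(\log n)$ steps throughout uniqueness \cite{BGPZ}. Li \cite{Li} gives near-linear bounds for the Glauber dynamics on these graphs. On lattice tori, optimal mixing is known strictly below the critical point, see Gheissari and Sinclair \cite{GS}.

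On general graphs, Guo and Jerrum \cite{GJ} proved polynomial mixing for $q=2$ and all $p$. For $q=2$, bounded degree and fixed $p<\pu$, entropy factorisation gives optimal bounds for several chains \cite{BCCPSV}. These results go through the Ising model. For $q\leq1$ there are efficient algorithms based on log-concavity \cite{ALOV}.

At the critical point of the complete graph with $1<q<2$, Blanca, Sinclair and Zhang \cite{BSZ} showed that the non-local Chayes--Machta dynamics mixes in $O(\log n\log\log n)$ steps. The comparison inequalities of \cite{BS} transfer this to the Glauber dynamics, but lose a polynomial factor. For the critical Ising model, polynomial slowdown is known for the spin Glauber dynamics at the tree threshold \cite{CCYZ} and for the mean-field Swendsen--Wang dynamics \cite{LNNP}. Deng, Garoni and Sokal \cite{DGS} observed numerically that some observables of the edge dynamics decorrelate very quickly at criticality. To our knowledge, no bound of optimal order was known for this dynamics at the critical point of the random regular graph or the complete graph, for any $q>1$.

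The case $q=1$ of Theorem~\ref{thm:clusters} is due to Nachmias and Peres \cite{NP}, and we follow their martingale approach. Critical cluster sizes on the complete graph were found by Luczak and {\L}uczak \cite{LL}. Theorem~\ref{thm:walk} is deduced from Theorem~\ref{thm:main} by a comparison with the static walk, in the spirit of Hermon and Sousi \cite{HS}.

\section{Proof Overview}\label{sec:overview}

Fix $d\geq3$, $q\geq1$ and $p\in(0,1)$, and write $b\coloneqq(d-1)\pmin$, so that $\delta=1-(q-1)b$. We assume only that $b\leq1$ and $\delta>0$. Then $\pmin$ and $(q-1)\pmin$ are both at most $1/2$, and the definition of $\pmin$ gives
\begin{equation}\label{eq:param}
p-\pmin=(q-1)\pmin(1-p),
\qquad
1-p=\frac{1-\pmin}{1+(q-1)\pmin}\geq\frac13.
\end{equation}
A loopless multigraph is \emph{admissible} if at most one of its vertices has degree greater than $d$. We prove Theorem~\ref{thm:main} for all admissible $G$. Expectations and covariances of functions of $\eta$ are taken under $\pi_G$. We write $\eta+e$ and $\eta-e$ for $\eta$ with $e$ set to open and to closed, and put $\nabla_ef(\eta)\coloneqq f(\eta+e)-f(\eta-e)$. A function $f$ is \emph{increasing} if $\nabla_ef\geq0$ for all $e$. The standard facts (F1)--(F5) that we use are listed in Appendix~\ref{app:facts}.

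\vskip0.2cm
\noindent\textbf{High-Level Strategy.}
Our starting point is the cut edge analysis of \cite{GGM}. If every refreshed edge were a cut edge, then the edges would evolve independently with parameter $\pmin$. Galanis, Goldberg and Mifsud treat the non-cut edges as an error term, and show that the error accumulated along a whole walker trajectory is bounded by a constant. We do the same with the exploration of a cluster in place of the trajectory. We show that this exploration meets only a constant number of non-cut edges in expectation, even when the expected size of the cluster diverges.

In \cite{GGM} the error is controlled by the sparsity estimates of \cite{BG}. We control it by counting degrees. A closed non-cut edge uses up two of the half-edges available to a cluster, whereas a closed cut edge uses up one. On the other hand, the odds that a non-cut edge is open are larger by a factor of $q$. When $q<2$, the loss outweighs the gain.

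This count is an exact identity whose remainder is an increasing function. By the FKG inequality, the remainder can be dropped from any covariance with an increasing function. We apply this to the clusters one at a time, and obtain an inequality which forces the monotone coupling to contract at a constant rate.

\paragraph{\normalfont\textbf{Non-cut edges and influences.}}
We first separate the state of an edge into an independent part, a cut edge correction and a noise term.

\begin{definition}[$\chi_e$, $\rho_e$, $\xi_e$, $N$]\label{def:edge}
Let $\chi_e$ be the indicator that $e$ is not a cut edge, and let $N\coloneqq\sum_e\chi_e$. Let $\rho_e\coloneqq\pmin+(p-\pmin)\chi_e$ and $\xi_e\coloneqq\eta(e)-\rho_e$.
\end{definition}

Summing over the edges gives
\begin{equation}\label{eq:decomp}
|\eta|=m\pmin+(p-\pmin)N+\sum_e\xi_e.
\end{equation}

\begin{definition}[Total influence]\label{def:influence}
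For $f\colon\{0,1\}^E\to\mathbb{R}$, let $I_ef\coloneqq\rho_e(1-\rho_e)\nabla_ef$ and $\I(f)\coloneqq\sum_e\E[I_ef]$.
\end{definition}

By (F1), $\rho_e$ is the conditional probability that $e$ is open given the other edges. So, for every function $w$ that does not depend on $\eta(e)$,
\begin{equation}\label{eq:ibp}
\E[w\,\xi_e]=0
\qquad\text{and}\qquad
\Cov(f,w\,\xi_e)=\E[w\,I_ef].
\end{equation}

\paragraph{\normalfont\textbf{Non-cut edges in one cluster.}}
We next restrict attention to the edges seen when exploring a single cluster.

\begin{definition}[$A_e$, $N_v$]\label{def:cluster}
Fix a vertex $v$ and let $C_v$ be the vertex set of its cluster. Let $A_e$ be the indicator that $e$ has an endpoint in $C_v$, and let $N_v\coloneqq\sum_eA_e\chi_e$.
\end{definition}

A shortest open path from $v$ to the endpoints of $e$ does not use $e$. Therefore $A_e$, like $\chi_e$, does not depend on $\eta(e)$. For $q=1$, the sum $\sum_eA_e\xi_e$ is, up to a constant factor, the cluster fluctuation of Aizenman, Kesten and Newman \cite{AKN}. Lemma~\ref{lem:identity} relates a weighted version of this sum to $N_v$.

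\begin{restatable}{lemma}{identityLem}\label{lem:identity}
Suppose that every vertex other than $v$ has degree at most $d$. There is an increasing function $R_v\geq-\deg(v)$ such that, for every configuration,
\[
(1-p)\,\delta\,N_v=\sum_eA_e(d-1+\chi_e)\,\xi_e-R_v.
\]
\end{restatable}

Taking expectations and covariances gives Lemma~\ref{lem:one}. Both lemmas are proved in Section~\ref{sec:one}.

\begin{restatable}{lemma}{oneLem}\label{lem:one}
Suppose that every vertex other than $v$ has degree at most $d$. Then, for every increasing $f$,
\[
\E[N_v]\leq\frac{\deg(v)}{(1-p)\delta}
\qquad\text{and}\qquad
\Cov(f,N_v)\leq\frac{d}{(1-p)\delta}\sum_e\E[A_e\,I_ef].
\]
\end{restatable}

\paragraph{\normalfont\textbf{From one cluster to the whole graph.}}
Summing Lemma~\ref{lem:one} over $v$ would count each edge as many times as there are vertices in the adjacent clusters. Instead, we reveal one cluster, delete it, and repeat. The remaining graph is again admissible, and each edge is counted exactly once. This gives our main inequality, which is proved in Section~\ref{sec:all}.

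\begin{restatable}{lemma}{allLem}\label{lem:all}
For every admissible $G$ and every increasing $f$,
\[
\Cov(f,|\eta|)\leq\frac{3}{2\delta}\,\I(f).
\]
\end{restatable}

The left-hand side equals $p(1-p)\frac{\mathrm{d}}{\mathrm{d}p}\E[f]$. For $q=1$ it equals $\I(f)$, which is Russo's formula. For $q>1$ it is at least $\I(f)$, by \eqref{eq:decomp}, \eqref{eq:ibp} and the FKG inequality. A reverse bound is not automatic. For example, covariances and pivotal probabilities have different orders in the critical planar model \cite{DM}.

Lemma~\ref{lem:all} also bounds the variance of $|\eta|$. In Section~\ref{sec:lower} we use this to prove the lower bound on the mixing time.

\begin{restatable}{lemma}{lowerLem}\label{lem:lower}
For every admissible $G$ with $m\geq1$ edges, $\tmix(G)\geq\frac12\log(\delta m)-5$.
\end{restatable}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

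\mainThm*

\begin{proof}
The lower bound is Lemma~\ref{lem:lower}. Let $\gamma\coloneqq2\delta/3$, let $P_t$ be the transition kernel, and let $\mathbf1$ and $\mathbf0$ be the all-open and all-closed configurations. Run the chains $\eta^+_t$ and $\eta^-_t$ from $\mathbf1$ and $\mathbf0$ under the monotone coupling of (F5). The expected number of edges on which they disagree is
\[
D(t)\coloneqq\E\big[|\eta^+_t|-|\eta^-_t|\big].
\]
Define
\[
f_t(\eta)\coloneqq\frac{P_t(\mathbf1,\eta)-P_t(\mathbf0,\eta)}{\pi_G(\eta)}
=\frac{P_t(\eta,\mathbf1)}{\pi_G(\mathbf1)}-\frac{P_t(\eta,\mathbf0)}{\pi_G(\mathbf0)},
\]
where the equality is reversibility. By (F5), $P_t(\eta,\mathbf1)$ is increasing in $\eta$ and $P_t(\eta,\mathbf0)$ is decreasing in $\eta$. Hence $f_t$ is increasing. (This observation is standard for monotone chains, see \cite{PeresWinkler}.) Since $\E[f_t]=0$, we have $D(t)=\Cov(f_t,|\eta|)$.

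The generator maps the function $|\eta|$ to $\sum_e(\rho_e-\eta(e))=-\sum_e\xi_e$. By \eqref{eq:ibp} and Lemma~\ref{lem:all},
\[
D'(t)=-\sum_e\E[f_t\,\xi_e]=-\I(f_t)\leq-\gamma\Cov(f_t,|\eta|)=-\gamma D(t).
\]
As $D(0)=m$, Markov's inequality gives
\begin{equation}\label{eq:coupling}
\P[\eta_t^+\neq\eta_t^-]\leq D(t)\leq m\,e^{-\gamma t}.
\end{equation}
Under the coupling, a chain with any initial state lies between $\eta^-_t$ and $\eta^+_t$, and so does a stationary chain. Therefore $\|P_t(\eta,\cdot)-\pi_G\|_{\mathrm{TV}}\leq me^{-\gamma t}$ for every $\eta$, and $\tmix(G)\leq\gamma^{-1}\log(4m)$.

If $h$ is an eigenfunction of the generator with eigenvalue $-\theta<0$, then $\E[h]=0$. Thus $e^{-\theta t}\|h\|_\infty=\|P_th\|_\infty\leq2me^{-\gamma t}\|h\|_\infty$ for all $t$, which forces $\theta\geq\gamma$.
\end{proof}

If one uniformly random edge is refreshed in each discrete step, then the same computation gives $D(t+1)=D(t)-\I(f_t)/m\leq(1-\gamma/m)D(t)$. This is the discrete-time bound stated in the introduction.

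\section{Counting non-cut edges in one cluster: Lemmas \ref{lem:identity} and \ref{lem:one}}\label{sec:one}

We compare the number of open edges in the cluster of $v$ with the sum of the degrees of its vertices. All degrees are taken in $G$. Let
\[
T_v\coloneqq d\sum_eA_e\,\eta(e)-\sum_{u\in C_v}\deg(u).
\]

\begin{lemma}\label{lem:T}
If every vertex other than $v$ has degree at most $d$, then $T_v$ is increasing and $T_v\geq-\deg(v)$.
\end{lemma}

\begin{proof}
The sum $\sum_eA_e\eta(e)$ counts the open edges of the cluster of $v$. Consider the effect of opening a closed edge $e$. If $e$ has no endpoint in $C_v$, then $T_v$ does not change. If $e$ has both endpoints in $C_v$, then $T_v$ increases by $d$.

Otherwise, $e$ joins $C_v$ to another cluster $C'$. This cluster has at least $|C'|-1$ open edges and does not contain $v$. Counting $e$ as well, $T_v$ increases by at least $d|C'|-\sum_{u\in C'}\deg(u)\geq0$.

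So $T_v$ is increasing, and its minimum is $T_v(\mathbf0)=-\deg(v)$.
\end{proof}

\identityLem*

\begin{proof}
Let $k_e\in\{0,1,2\}$ be the number of endpoints of $e$ in $C_v$. Then $\sum_{u\in C_v}\deg(u)=\sum_ek_e$, so
\begin{equation}\label{eq:Tsum}
T_v=\sum_eA_e\big(d\,\eta(e)-k_e\big).
\end{equation}
Fix an edge $e$ with $A_e=1$.

Suppose first that $e$ is a cut edge. Then both of its endpoints are in $C_v$ exactly when it is open, so $k_e=1+\eta(e)$. Since $\eta(e)=\xi_e+\pmin$,
\begin{equation}\label{eq:cutcase}
d\,\eta(e)-k_e=(d-1)\eta(e)-1=(d-1)\xi_e-(1-b).
\end{equation}

Suppose next that $e$ is not a cut edge. Then $k_e=2$ and $\eta(e)=\xi_e+p$. By \eqref{eq:param},
\[
(1-p)\delta=(1-p)-(d-1)(p-\pmin)=1+b-dp.
\]
Therefore
\begin{equation}\label{eq:noncutcase}
d\,\eta(e)-k_e=d\,\xi_e+dp-2=d\,\xi_e-(1-b)-(1-p)\delta.
\end{equation}

Substituting \eqref{eq:cutcase} and \eqref{eq:noncutcase} into \eqref{eq:Tsum} gives
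\[
T_v=\sum_eA_e(d-1+\chi_e)\,\xi_e-(1-b)\sum_eA_e-(1-p)\,\delta\,N_v.
\]
This is the required identity, with $R_v\coloneqq T_v+(1-b)\sum_eA_e$. Each $A_e$ is increasing and non-negative, and $b\leq1$. So the stated properties of $R_v$ follow from Lemma~\ref{lem:T}.
\end{proof}

\oneLem*

\begin{proof}
The weight $A_e(d-1+\chi_e)$ does not depend on $\eta(e)$, so \eqref{eq:ibp} applies to it. Taking expectations in Lemma~\ref{lem:identity} gives $(1-p)\delta\,\E[N_v]=-\E[R_v]\leq\deg(v)$. Taking covariances with $f$ gives
\[
(1-p)\,\delta\Cov(f,N_v)=\sum_e\E\big[A_e(d-1+\chi_e)\,I_ef\big]-\Cov(f,R_v).
\]
Both $f$ and $R_v$ are increasing, so $\Cov(f,R_v)\geq0$ by (F2). Also $I_ef\geq0$ and $d-1+\chi_e\leq d$. The result follows.
\end{proof}

\section{Removing clusters one at a time: Proof of Lemma \ref{lem:all}}\label{sec:all}

For $U\subseteq V$, let $\overline N(U)$ be the expected number of non-cut edges under $\pi_{G[U]}$, with $\overline N(\emptyset)=0$.

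\begin{lemma}\label{lem:Nbar}
If $U'\subseteq U$, then $\overline N(U')\leq\overline N(U)$.
\end{lemma}

\begin{proof}
By (F3), $\pi_{G[U']}$ is obtained from $\pi_{G[U]}$ by conditioning all edges outside $G[U']$ to be closed. This is a decreasing event, and each $\chi_e$ is increasing. By (F2), an edge of $G[U']$ is therefore no more likely to be a non-cut edge under $\pi_{G[U']}$ than under $\pi_{G[U]}$. The other edges of $G[U]$ contribute non-negative terms to $\overline N(U)$.
\end{proof}

\begin{lemma}\label{lem:peel}
For every admissible $G$ and every increasing $f$,
\[
\Cov(f,N)\leq K\,\I(f),\qquad\text{where }K\coloneqq\frac{d}{(1-p)\delta}.
\]
\end{lemma}

\begin{proof}
We use induction on $|V|$. Both sides vanish if $G$ has no edges. Otherwise, let $v$ be a vertex of maximum degree, so that all other vertices have degree at most $d$. Let $\mathcal F$ be the $\sigma$-field generated by $C_v$ and the states of the edges with an endpoint in $C_v$. Let $H\coloneqq G[V\setminus C_v]$. This graph is admissible, has fewer vertices than $G$, and its edges are those with $A_e=0$. By (F3), conditionally on $\mathcal F$, the configuration on $H$ has law $\pi_H$.

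No open path leaves $C_v$. Hence $N_v$ is $\mathcal F$-measurable, and every edge of $H$ has the same cut status in $H$ as in $G$. In particular, $N=N_v+N^H$, where $N^H$ counts the non-cut edges of $H$. The law of total covariance gives
\begin{equation}\label{eq:total}
\Cov(f,N)=\Cov(f,N_v)+\Cov\big(f,\overline N(V\setminus C_v)\big)+\E\big[\Cov(f,N^H\mid\mathcal F)\big].
\end{equation}

By Lemma~\ref{lem:one}, the first term is at most $K\sum_e\E[A_e\,I_ef]$.

The set $C_v$ grows with $\eta$, so $\overline N(V\setminus C_v)$ is a decreasing function of $\eta$ by Lemma~\ref{lem:Nbar}. By (F2), the second term is at most $0$.

For the third term, fix the information in $\mathcal F$. Then $f$ is an increasing function of the configuration on $H$. For an edge $e$ of $H$, the quantities $\rho_e$ and $\nabla_ef$ are the same whether they are computed in $H$ or in $G$. The induction hypothesis therefore gives
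\[
\Cov(f,N^H\mid\mathcal F)\leq K\sum_e(1-A_e)\,\E[I_ef\mid\mathcal F].
\]
As $A_e$ is $\mathcal F$-measurable, the third term is at most $K\sum_e\E[(1-A_e)\,I_ef]$.

Adding the three bounds in \eqref{eq:total} completes the induction.
\end{proof}

\allLem*

\begin{proof}
By \eqref{eq:decomp} and \eqref{eq:ibp}, we have $\Cov(f,|\eta|)=\I(f)+(p-\pmin)\Cov(f,N)$. By Lemma~\ref{lem:peel} and \eqref{eq:param}, this is at most
\[
\Big(1+\frac{(q-1)\,d\,\pmin}{\delta}\Big)\I(f)=\frac{1+(q-1)\pmin}{\delta}\,\I(f)\leq\frac3{2\delta}\,\I(f).\qedhere
\]
\end{proof}

\section{Lower bounding the mixing time: Proof of Lemma \ref{lem:lower}}\label{sec:lower}

\lowerLem*

\begin{proof}
Let $s\coloneqq\sqrt{3m/(2\delta)}\geq1$ and $a\coloneqq\E[|\eta|]$. Lemma~\ref{lem:all} with $f=|\eta|$ gives $\Var(|\eta|)\leq s^2$. Suppose that $0\leq t\leq\frac12\log(\delta m)-5$. Since $1-p\geq1/3$,
\[
\ell\coloneqq m(1-p)e^{-t}\geq\frac{e^5}3\sqrt{m/\delta}\geq36s.
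\]

Couple $\eta_t^+$ monotonically with a stationary chain $\eta'_t$. Let $W$ count the edges that are closed in $\eta'_0$ and are not refreshed by time $t$. Then $|\eta^+_t|\geq|\eta'_t|+W$. By (F4), $W$ dominates a binomial random variable with mean $\ell$. So Chebyshev's inequality gives $\P[W<6s]\leq\P[W<\ell/2]\leq4/\ell\leq1/9$. It also gives $\P\big[\,\big||\eta'_t|-a\big|\geq3s\big]\leq1/9$.

Hence the event $\{|\eta|\geq a+3s\}$ has probability at least $7/9$ under the law of $\eta^+_t$, and at most $1/9$ under $\pi_G$. So the chain has not mixed by time $t$.
\end{proof}

\section{Clusters and walkers at the threshold: Theorems \ref{thm:clusters} and \ref{thm:walk}}\label{sec:threshold}

At $p=\pu$ with $q<2$, we have $\pmin=1/(d-1)$ and $\delta=2-q$. We will use Burkholder's weak-type inequality \cite[Theorem 3.1]{Burkholder}: if $M_0=0,M_1,\dots,M_m$ is a martingale and $x>0$, then
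\begin{equation}\label{eq:burkholder}
\P\Big[\sum_{j=1}^m(M_j-M_{j-1})^2\geq x^2\Big]\leq\frac{3\,\E|M_m|}{x}.
\end{equation}

\clusterThm*

\begin{proof}
By (F4), we may assume that $p=\pu$. Starting from $v$, repeatedly reveal an unrevealed edge that has an endpoint already known to be in $C_v$, until no such edge remains. The revealed edges $e_1,\dots,e_\tau$ are exactly those with $A_e=1$, so $\tau\geq|C_v|-1$. For $0\leq j\leq m$, let
\[
Y_j\coloneqq\sum_{i\leq\min(j,\tau)}\big((d-1)\eta(e_i)-1\big).
\]
Every revealed edge satisfies $k_e\geq1+\eta(e)$. So \eqref{eq:Tsum} and Lemma~\ref{lem:T} give $Y_m\geq T_v\geq-d$.

Write $Y_j=M_j+B_j$, where $M$ is a martingale, $B$ is predictable and $M_0=B_0=0$. By (F1), the conditional probability that $e_i$ is open given the earlier edges lies in $[\pmin,p]$. Hence $B$ is non-decreasing. By \eqref{eq:ibp}, \eqref{eq:param} and Lemma~\ref{lem:one},
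\[
\E[B_m]=\E[Y_m]=(d-1)(p-\pmin)\,\E[N_v]=(q-1)(1-p)\,\E[N_v]\leq\frac{(q-1)d}{2-q}.
\]
Since $M_m$ has mean zero and $M_m\geq-d-B_m$,
\[
\E|M_m|=2\,\E[\max(-M_m,0)]\leq2\big(d+\E[B_m]\big)\leq\frac{2d}{2-q}.
\]
For $j\leq\tau$, we have $|M_j-M_{j-1}|\geq(d-1)\min(\pmin,1-p)\geq2/3$. If $|C_v|>k$ then $\tau\geq k$, so \eqref{eq:burkholder} with $x=\frac23\sqrt k$ gives the first bound.

If some cluster has more than $k$ vertices, then more than $k$ vertices $u$ satisfy $|C_u|>k$. The second bound follows by Markov's inequality.
\end{proof}

\walkThm*

\begin{proof}
Let $X_t$ be the position of the walker. The joint process is reversible with respect to $\pi_G\times\pi_V$, where $\pi_V$ is uniform on $V$. By Lemma~\ref{lem:lower}, the edges alone need time $\Omega(\mu^{-1}\log n)$ to mix. The walker moves at rate at most $1$ in a graph of degree $d$, so it needs time $\Omega(\log n)$. This proves the lower bound.

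For the upper bound, we first bound the spectral gap. Given $F\colon\{0,1\}^E\times V\to\mathbb R$, write $F_x\coloneqq F(\cdot,x)$, and let
\begin{gather*}
\mathcal E_{\mathrm{env}}\coloneqq\frac1n\sum_{x\in V}\sum_{e\in E}\E\big[\rho_e(1-\rho_e)(\nabla_eF_x)^2\big],\\
\mathcal E_{\mathrm w}\coloneqq\frac1{nd}\sum_{e=\{x,y\}\in E}\E\big[\eta(e)(F_x-F_y)^2\big],
\qquad
\mathcal E_0\coloneqq\frac1{nd}\sum_{\{x,y\}\in E}\E\big[(F_x-F_y)^2\big].
\end{gather*}
The Dirichlet form of the joint process is $\mu\,\mathcal E_{\mathrm{env}}+\mathcal E_{\mathrm w}$. Let $\gamma\coloneqq\frac23(2-q)$. Theorem~\ref{thm:main} and the tensorisation of variance give
\begin{equation}\label{eq:tensor}
\Var_{\pi_G\times\pi_V}(F)\leq\gamma^{-1}\mathcal E_{\mathrm{env}}+\lambda^{-1}\mathcal E_0.
\end{equation}

Fix $e=\{x,y\}$ and let $h\coloneqq F_x-F_y$. Then
\[
h(\eta)^2\leq2h(\eta+e)^2+4(\nabla_eF_x)^2+4(\nabla_eF_y)^2.
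\]
Since $\rho_e\geq1/d$, we have $\E[h(\eta+e)^2]\leq d\,\E[\eta(e)h^2]$. Also $\rho_e(1-\rho_e)\geq1/(3d)$. Summing over $e$ gives $\mathcal E_0\leq2d\,\mathcal E_{\mathrm w}+12\,\mathcal E_{\mathrm{env}}$. By \eqref{eq:tensor}, the joint process has spectral gap $\gamma'\geq c\min(1,\mu)$, for some $c=c(d,q,\lambda)>0$.

Now start from any state, and couple $\eta_t$ monotonically with a stationary copy $\eta'_t$. By \eqref{eq:coupling}, the two agree at time $t_1\coloneqq(\gamma\mu)^{-1}\log(8m)$ with probability at least $7/8$. The first marginal of $(\eta'_{t_1},X_{t_1})$ is $\pi_G$, so the law of this pair has density at most $n$ with respect to $\pi_G\times\pi_V$. Started from this law, the joint process is within total variation distance $\frac12\sqrt n\,e^{-\gamma't}$ of stationarity at time $t$. This equals $1/8$ at $t_2\coloneqq\log(4\sqrt n)/\gamma'$. Hence $\tmix^{(\mu,p,q)}(G)\leq t_1+t_2=O((1+1/\mu)\log n)$.
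\end{proof}

\appendix

\section{Standard properties of the model}\label{app:facts}

The following hold on every finite multigraph for $q\geq1$, see \cite[Chapters 3 and 8]{Grimmett}. They also hold when $p$ depends on the edge.

\begin{enumerate}[(F1)]
\item Given the states of all other edges, $e$ is open with probability $\rho_e$.
\item (FKG inequality.) If $f$ and $g$ are increasing, then $\Cov(f,g)\geq0$.
\item Conditioning a set of edges to be closed gives the random cluster measure of the graph without those edges. On a disjoint union of graphs, the measure is a product. Hence, given $C_v$ and the states of the edges touching it, the remaining configuration has law $\pi_{G[V\setminus C_v]}$.
\item The measure $\pi_G$ is stochastically increasing in $p$. It dominates independent percolation with parameter $\pmin$, and is dominated by independent percolation with parameter $p$.
\item (Monotone coupling.) Run several copies of the dynamics with the same refresh times. At each refresh of $e$, draw one uniform $U\in(0,1)$, and in each copy make $e$ open exactly when $U\leq\rho_e$. Since $\rho_e$ is increasing, this preserves the coordinatewise order between the copies.
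\end{enumerate}

\section{Edge-dependent parameters}\label{app:weights}

Suppose that each edge $e$ has its own parameter $p_e\in(0,1)$. Let $r_e\coloneqq p_e/(q(1-p_e)+p_e)$ and $a_e\coloneqq r_e/(1+r_e)$, and now put $\rho_e\coloneqq r_e+(p_e-r_e)\chi_e$. On a $d$-regular graph with all $p_e=p$, the hypothesis below is exactly $p\leq\pu$.

\begin{theorem}\label{thm:weights}
Let $1\leq q<2$, and suppose that $\sum_{e\ni u}a_e\leq1$ for all but at most one vertex $u$. Then $\tmix(G)\leq\frac2{2-q}\log(8m)$.
\end{theorem}

\begin{proof}
Let $v$ be the exceptional vertex, or any vertex if there is none. Let
\[
T_v\coloneqq\sum_eA_e\,\eta(e)-\sum_{u\in C_v}\sum_{e\ni u}a_e=\sum_eA_e\big(\eta(e)-a_ek_e\big).
\]
As in Lemma~\ref{lem:T}, this is increasing. Indeed, attaching a cluster $C'$ adds at least $|C'|$ to the first sum and at most $|C'|$ to the second.

Let $c_e\coloneqq a_e(1-p_e)$. Direct calculation gives
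\[
(1-a_e)r_e=a_e,\qquad 2a_e-p_e=(2-q)c_e,\qquad(1-a_e)(p_e-r_e)=(q-1)c_e.
\]
By the first two identities, $\eta(e)-a_ek_e$ equals $(1-a_e)\xi_e$ for a cut edge touching $C_v$, and equals $\xi_e-(2-q)c_e$ for a non-cut edge touching $C_v$. Therefore
\[
(2-q)\sum_eA_e\,c_e\chi_e=\sum_eA_e(1-a_e+a_e\chi_e)\,\xi_e-T_v.
\]
The hypothesis is inherited by induced subgraphs, and $c_e\geq0$. So the proofs of Lemmas~\ref{lem:one}, \ref{lem:Nbar} and \ref{lem:peel} apply with $c_e\chi_e$ in place of $\chi_e$. They give $\Cov(f,\sum_ec_e\chi_e)\leq\I(f)/(2-q)$ for every increasing $f$.

By the first and third identities, the function $g\coloneqq\sum_e(1-a_e)\eta(e)$ satisfies
\[
g=\sum_ea_e+(q-1)\sum_ec_e\chi_e+\sum_e(1-a_e)\xi_e.
\]
Hence $\Cov(f,g)\leq\big(1+\frac{q-1}{2-q}\big)\I(f)=\I(f)/(2-q)$.

With $f_t$ as in Section~\ref{sec:mainproof}, let $D(t)\coloneqq\E[g(\eta_t^+)-g(\eta_t^-)]=\Cov(f_t,g)$. Since $1-a_e\geq1/2$,
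\[
D'(t)=-\sum_e(1-a_e)\,\E[I_ef_t]\leq-\tfrac12\I(f_t)\leq-\tfrac12(2-q)D(t).
\]
Thus $\P[\eta_t^+\neq\eta_t^-]\leq2D(t)\leq2m\,e^{-(2-q)t/2}$, and the result follows.
\end{proof}

\end{document}
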